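\documentclass[12pt]{amsart}
\usepackage[text={440pt,576pt},centering]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{alg}[thm]{Algorithm}

\renewcommand\AA{\mathbb A}
\newcommand\FF{\mathbb F}
\newcommand\KK{\mathbb K}
\newcommand\PP{\mathbb P}
\newcommand\ZZ{\mathbb Z}
\newcommand\Gm{\mathbb G_m}
\newcommand\OO{\mathcal O}
\newcommand\kk{\Bbbk}
\newcommand\xx{\mathbf x}
\newcommand\yy{\mathbf y}
\newcommand\ww{\mathbf w}
\newcommand\uu{\mathbf u}
\newcommand\vv{\mathbf v}
\newcommand\ttt{\mathbf t}
\newcommand\one{\mathbf 1}
\newcommand\qq{\mathfrak q}
\newcommand\GL{\mathit{GL}}
\newcommand\SL{\mathit{SL}}
\newcommand\wt{\widetilde}
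\newcommand\ol{\overline}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Binomiality after an automorphism is undecidable]{Can an algorithm tell when an ideal is binomial after a polynomial automorphism?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Can one decide whether some automorphism of a polynomial ring makes a
given ideal binomial?  Katth\"an, Micha\l{}ek, and Miller showed that
one can if the automorphism ranges over a prescribed algebraic group.
For the full automorphism group the answer is no.  Over any field, no
algorithm decides whether
\begin{itemize}
\item an ideal is binomial, or unital, after an automorphism, even if
the ideal is radical and all but one of its generators are fixed
unital binomials;
\item two irreducible affine varieties are isomorphic; or
\item a torus of given dimension acts faithfully on an irreducible
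affine variety.
\end{itemize}
The second item answers a question of Totaro.  In contrast, over a
computable algebraically closed field there is an algorithm to
\begin{itemize}
\item decide whether a projective variety, normal or not, is toric.
\end{itemize}
The corresponding question for affine varieties remains open.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

A change of coordinates can hide the fact that an ideal $I$ in
$\kk[\xx]=\kk[x_1,\dots,x_n]$ is \emph{binomial}, that is, generated by
polynomials with at most two terms.  It can likewise hide that $I$ is
\emph{unital}, that is, generated by monomials and differences of
monomials.  Eisenbud and Sturmfels \cite{ES96} asked how to undo a
linear change of coordinates.  Katth\"an, Micha\l{}ek, and Miller
\cite{KMM19} solved this problem for every algebraic group of
automorphisms given in advance.  For prime ideals and linear changes,
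much faster tests have since been obtained from symmetry Lie algebras
\cite{MP23,KV24,BDGMM26}.

All of these algorithms search a finite-dimensional group.  The
introduction of \cite{KMM19} asks for algorithms that search the whole
automorphism group, and its conclusion asks whether nonnormal
projective toric varieties can be recognized.  This paper treats the
following tasks, where $I.\gamma$ is the image of $I$ under~$\gamma$.
\begin{enumerate}
\item[(A1)] Decide whether $I.\gamma$ is binomial for some automorphism
$\gamma$ of $\kk[\xx]$.
\item[(A2)] Decide whether $I.\gamma$ is unital for some automorphism
$\gamma$ of $\kk[\xx]$.
\item[(A3)] Find the largest $r$ such that the algebra $\kk[\xx]/I$ has
a faithful $\ZZ^r$-grading.
\item[(A4)] Decide whether a projective variety has a torus action with
a dense orbit.
\end{enumerate}
The first three turn out to be impossible.  In the statements,
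$\Omega\subseteq\ZZ^8$ is a fixed set with undecidable membership
problem (Section~\ref{sub:orbits}), $\FF$ is the prime field of~$\kk$,
and $\KK$ is an algebraic closure of~$\kk$.

\begin{thm}\label{t:binomial}
Let $\kk$ be any field.  There are an integer $n$, unital binomials
$f_0,\dots,f_N$ in $n$ variables, and an algorithm that assigns to each
$\uu\in\ZZ^8$ a polynomial $f_\uu\in\FF[\xx]$, such that the ideals
$$
 I=\langle f_0,f_1,\dots,f_N\rangle\quad\text{and}\quad
 I_\uu=\langle f_\uu,f_1,\dots,f_N\rangle
$$
of $\kk[\xx]$ are radical and the following are equivalent.
\begin{enumerate}
\item $\uu\in\Omega$.
\item $I_\uu.\gamma=I$ for some tame automorphism $\gamma$ of $\kk[\xx]$.
\item $I_\uu.\gamma$ is unital for some automorphism $\gamma$ of $\kk[\xx]$.
\item $I_\uu.\gamma$ is binomial for some automorphism $\gamma$ of $\kk[\xx]$.
\item $\KK[\xx]/I_\uu\KK[\xx]$ is isomorphic to the quotient of a
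polynomial ring over $\KK$, in any number of variables, by a binomial
ideal.
\end{enumerate}
The theorem also holds with ``are radical'' replaced by ``have prime
radicals''.
\end{thm}

Thus (A1) and (A2) stay undecidable if one restricts to tame
automorphisms, adds variables, or extends the field.  It also follows
that no computable function bounds the degree of the required
automorphism (Corollary~\ref{c:degree}).

\begin{thm}\label{t:grading}
Let $\kk$ be any field.  There are a finitely generated domain $A$
over~$\kk$ and an algorithm that assigns to each $\uu\in\ZZ^8$ a
presentation, with coefficients in $\FF$ and a fixed number of
generators, of a domain $A_\uu$ over~$\kk$, such that
\begin{enumerate}
\item if $\uu\in\Omega$ then $A_\uu\cong A$; and
\item if $\uu\notin\Omega$ then the largest rank of a faithful grading
is smaller for $A_\uu$ than for~$A$.
\end{enumerate}
In particular, {\rm(A3)} is impossible even for prime ideals, and the
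isomorphism problem for irreducible affine varieties over $\kk$ is
undecidable.
\end{thm}

Totaro asked in 2007 whether isomorphism of varieties is decidable; see
\cite{Poo11}.  Poonen \cite[Section~13.1]{Poo14} lists the problem as
open for finitely generated commutative algebras over every field, and
for finitely generated commutative rings.  The case $\kk=\FF_p$ of
Theorem~\ref{t:grading} settles the latter as well.  The closest earlier
undecidability results known to us concern automorphisms that move a
point into a subvariety \cite{Poo11} and embeddings of one variety in
another \cite{KC19}.  Decidable cases of the isomorphism problem for
projective schemes appear in \cite{Yas21}.

Task (A4) is Problem~2 of \cite{KMM19}, where the normal case is solved.

\begin{thm}\label{t:projective}
Over a computable algebraically closed field,
Algorithm~\ref{a:projective} finds the largest dimension of a torus
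that acts faithfully on a given projective variety.  In particular, it
solves {\rm(A4)} with no normality hypothesis.
\end{thm}

We do not know whether Theorem~\ref{t:binomial} holds for prime ideals.
Problems~1 and~3 of \cite{KMM19}, on recognizing affine space and affine
toric varieties, are not settled here.

\subsection*{Methods}

The surface $ab=z^2-z$ is a bundle of affine lines over a line with two
origins, an observation of Danielewski \cite{Dan89,Fie94}.  A
translation along the fibers therefore moves the two lines over $a=0$
by amounts that determine each other.  We add parameters and pinch the
two lines in different ways.  The translations that survive form the
intersection of two subalgebras, and this intersection encodes
Mihailova's undecidable membership problem \cite{Mih58}.  The outcome
is a family of affine schemes over the punctured line that is trivial
when $\uu\in\Omega$, and that otherwise has no $\Gm$-action moving the
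base (Section~\ref{s:family}).  Theorem~\ref{t:grading} follows quickly
(Section~\ref{s:gradings}).

For Theorem~\ref{t:binomial}, the family is encoded by three subbundles
of a vector bundle, which are unital for the trivial family.  A fourth
subvariety, isomorphic to a torus, forces every binomial presentation
to supply a $\Gm$-action that moves the base
(Section~\ref{s:binomial}).

\subsection*{Conventions}

Varieties are reduced and irreducible.  A $\ZZ^r$-grading of a domain is
\emph{faithful} if the degrees of its nonzero homogeneous elements
generate~$\ZZ^r$.  An automorphism is \emph{tame} if it is a product of
affine and triangular ones.  All objects in
Sections~\ref{s:family}--\ref{s:binomial} are defined over~$\FF$, so
$\kk$ need not be computable.  Isomorphisms are constructed over~$\FF$,
and obstructions are proved over~$\KK$, where the same letters denote
the base extensions.  We use freely that units in a $\ZZ^r$-graded
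domain are homogeneous, and that an action of a torus stabilizes each
irreducible component and lifts to the normalization.

\section{An undecidable family of schemes}\label{s:family}

\subsection{Orbits and subalgebras}\label{sub:orbits}

The product of two free groups of rank~$2$ has a finitely generated
subgroup with undecidable membership problem \cite{Mih58}; see also
\cite[Section~IV.4]{LS77}.  Embed the free group in $\SL_2(\ZZ)$ to
obtain
$$
 \Gamma=\langle\sigma_1,\dots,\sigma_k\rangle\subseteq
 \SL_2(\ZZ)\times\SL_2(\ZZ).
$$
This group acts by left multiplication on the lattice $\ZZ^8$ of pairs
of $2\times2$ integer matrices.  Let $\vv$ be the pair of identity
matrices.  The orbit $\Omega=\Gamma\vv$ is $\Gamma$ itself, so
membership in $\Omega$ is undecidable.

Set $R=\FF[t_1^{\pm1},\dots,t_8^{\pm1}]$ and $Q=R[t_0^{\pm1}]$.  The
group $\Gamma$ acts on $Q$ by $\sigma\ttt^\uu=\ttt^{\sigma\uu}$ and
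$\sigma t_0=t_0$.  For $f\in Q$, define $f^{(0)},f^{(1)}\in R$ by
$$
 f\equiv f^{(0)}+f^{(1)}(t_0-1)\pmod{(t_0-1)^2}.
$$
Let $P$ be the product of $2k+1$ copies of $Q$, indexed by
$j=-k,\dots,k$.  It has subalgebras
\begin{align*}
 B_0&=\{f\in P\mid f_i=\sigma_if_{-i}\text{ for }i=1,\dots,k\},\\
 B_1&=\Big\{f\in P\;\Big|\; f_j^{(0)}\text{ is independent of $j$, and }
 f_0^{(1)}=\sum_{i=1}^k\big(f_i^{(1)}-f_{-i}^{(1)}\big)\Big\}.
\end{align*}
The ring $P$ is finite over $B_0$, which surjects onto each factor.  It
is finite over $B_1$, which contains $(t_0-1)^2P$ and the diagonal copy
of~$R$.  Define a vector subspace of $Q$ and elements of $Q$ by
$$
 M=\{f_0\mid f\in B_0\cap B_1\}\quad\text{and}\quad
 c_\uu=(\ttt^\uu-\ttt^\vv)(t_0-1).
$$

\begin{lemma}\label{l:orbit}
$c_\uu\in M$ if and only if $\uu\in\Omega$.
\end{lemma}
\begin{proof}
The subspace $\sum_i(\sigma_i-1)R$ contains $(\sigma-1)R$ for all
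$\sigma\in\Gamma$, so the quotient of $R$ by it has a basis indexed by
the $\Gamma$-orbits in $\ZZ^8$.  Hence $\uu\in\Omega$ if and only if
$\ttt^\uu-\ttt^\vv=\sum_i(\sigma_i-1)h_i$ for some $h_i\in R$.  If
$f\in B_0\cap B_1$ has $f_0=c_\uu$, then $h_i=f_{-i}^{(1)}$ is a
solution.  Conversely, a solution yields such an $f$, with
$f_{-i}=h_i(t_0-1)$ and $f_i=\sigma_if_{-i}$.
\end{proof}

\subsection{Pinching a Danielewski surface}\label{sub:pinch}

Set
$$
 E=\FF\big[a,b,z,(a^2-a+1)^{-1}\big]/\langle ab-z^2+z\rangle
 \quad\text{and}\quad \wt D=P\otimes_\FF E.
$$
Then $\wt Z=\spec\wt D$ is a disjoint union of smooth, geometrically
irreducible varieties $\wt Z_j$, one for each factor of~$P$.
Restriction to $z=0$ and to $z=1$ identifies $\wt D/a\wt D$ with
$P[b]\times P[b]$.

\begin{defn}
Let $D\subseteq\wt D$ be the preimage of $B_0[b]\times B_1[b]$, and let
$Z=\spec D$.
\end{defn}

The ring $\wt D$ is finite over $D$, so $D$ is finitely generated by the
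Artin--Tate lemma.  Since $a\wt D\subseteq D$, the map $\nu:\wt Z\to Z$
is the normalization and is an isomorphism where $a\ne0$.  It identifies
the loci $\{a=0,\ z=t_0=1\}$ of all the components $\wt Z_j$ with one
another.  Thus the zero set of the conductor meets every $\wt Z_j$ and
lies in $\{a=0\}$.

Let $\Lambda=\spec Q[b]$ be the divisor $\{a=z=0\}$ in $\wt Z_0$.  The
restriction $D\to Q[b]$ is surjective.  Moreover, $D$ contains a
function that is $1$ on $\Lambda$ and $0$ on the rest of $\{a=0\}$.
Hence $\Lambda$ is also a closed subscheme of $Z$, and
$\nu^{-1}(\Lambda)=\Lambda$ as sets.

Introduce a parameter $s$.  For $c\in Q$, let
$$
 \Sigma_c=\{b=(s-1)c\}\subseteq\Lambda\times\AA^1\subseteq Z\times\AA^1.
$$
For any scheme $X$ over the $s$-line, $X^\times$ denotes the open subset
where $s\ne0$.

\begin{prop}\label{p:translate}
If $c\in M$, then some $\FF[a,s]$-algebra automorphism $\varphi$ of
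$D[s]$ is congruent to the identity modulo $(a-1)^2$ and takes the
ideal of $\Sigma_0$ to the ideal of\/~$\Sigma_c$.
\end{prop}
\begin{proof}
Choose $g\in B_0\cap B_1$ with $g_0=c$, and put $f=(s-1)(a-1)^2g$.  The
substitution
\begin{equation}\label{eq:translate}
 z\mapsto z+af,\qquad b\mapsto b+(2z-1)f+af^2
\end{equation}
respects the relation $ab=z^2-z$.  It defines an automorphism $\varphi$
of $\wt D[s]$ over $P[a,s]$, whose inverse is given by $-f$.  Modulo~$a$
it sends $b$ to $b-(s-1)g$ where $z=0$, and to $b+(s-1)g$ where $z=1$.
Therefore it restricts to an automorphism of $D[s]$, and it takes the
ideal of $\Sigma_0$ to that of~$\Sigma_c$.  Finally,
$(a-1)^2\wt D\cap D=(a-1)^2D$ because $(a-1)^2\equiv1$ modulo~$a$.  This
gives the congruence in $D[s]$.
\end{proof}

\begin{prop}\label{p:rigid}
Work over $\KK$.  Suppose that $\Gm$ acts on $(Z\times\AA^1)^\times$,
stabilizing $\Sigma_c^\times$, and that $s$ is homogeneous of degree
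$d\neq0$.  Then $c\in M$.
\end{prop}
\begin{proof}
Lift the action to the normalization.  It stabilizes each component,
the zero set of the conductor, and $\Sigma_c^\times$.  Let $\lambda$ be
the coordinate on $\Gm$.  Extend the coaction $\lambda$-linearly to an
automorphism $\rho$ of $\wt D[s^{\pm1},\lambda^{\pm1}]$; it specializes
to the identity at $\lambda=1$.

Fix one component, and let $\wt C$ be the corresponding factor of
$\wt D[s^{\pm1},\lambda^{\pm1}]$.  The units $t_0,\dots,t_8$ and
$a^2-a+1$ are homogeneous there.  The last one equals $1$ on the zero
set of the conductor, which is nonempty and stable, so it has
degree~$0$.  Thus $\rho(a)^2-\rho(a)=a^2-a$.  This forces
$\rho(a)\in\{a,1-a\}$, and setting $\lambda=1$ shows that $\rho(a)=a$.
Consequently $\rho$ restricts to an automorphism of the subring
$$
 C=Q\big[a,(a^2-a+1)^{-1},s^{\pm1},\lambda^{\pm1}\big]\subseteq\wt C.
$$

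The ring $\wt C[a^{-1}]$ is a polynomial ring in $z$ over the domain
$C[a^{-1}]$.  Hence $\rho(z)=\alpha z+\beta$, with $\alpha,\beta\in
C[a^{-1}]$ and $\alpha$ a unit.  A unit that specializes to $1$ at
$\lambda=1$ is a power of $\lambda$, say $\alpha=\lambda^e$.  Then
$\beta$ lies in $\wt C\cap C[a^{-1}]$, which equals $C$ because
$C/aC\to\wt C/a\wt C$ is injective.  Modulo $a$ the element $z$ is
idempotent, so it is invariant.  This means that
$(\lambda^e-1)z+\beta\equiv0$ modulo~$a$.  Setting $z=0$ shows that $a$
divides $\beta$, and then setting $z=1$ shows that $e=0$.

Taking all components together, we conclude that $\rho$ acts on $z$ and
$b$ by \eqref{eq:translate}, for some $f$ whose reduction $\ol f$
modulo~$a$ lies in $P[s^{\pm1},\lambda^{\pm1}]$.  Since $b\in D$, we
have $\rho(b)\in D[s^{\pm1},\lambda^{\pm1}]$.  Restricting to the two
parts of $\{a=0\}$ gives
$$
 \ol f\in(B_0\cap B_1)[s^{\pm1},\lambda^{\pm1}],\quad\text{and hence}\quad
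 \ol f_0\in M[s^{\pm1},\lambda^{\pm1}].
$$

Now use that $\Sigma_c^\times$ is stable.  On $\wt Z_0$, the function
$\rho\big(b-(s-1)c\big)$ must vanish on $\Sigma_c^\times\times\Gm$,
which says that
$$
 \ol f_0=(s-1)c-(\lambda^ds-1)\rho(c).
$$
Here $\rho(c)\in Q[\lambda^{\pm1}]$, because $t_0,\dots,t_8$ are
homogeneous.  Setting $s=1$ yields $(1-\lambda^d)\rho(c)\in
M[\lambda^{\pm1}]$.  The module $(Q/M)[\lambda^{\pm1}]$ is free over
$\KK[\lambda^{\pm1}]$ and $d\neq0$, so $\rho(c)\in M[\lambda^{\pm1}]$.
Set $\lambda=1$.
\end{proof}

\subsection{Ambient automorphisms}\label{sub:ambient}

The next lemma is Whitehead's trick from linear algebra.  Its nonlinear
form is the usual device for extending isomorphisms between
subvarieties of affine space; compare \cite{Kal91}.  We use both forms.

\begin{lemma}\label{l:whitehead}
Let $C$ be a ring and $f\in C$.  Let $\Phi$ and $\Psi$ be polynomial
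self-maps of $\AA^l_C$ that are congruent to the identity modulo~$f$.
Then some product $W$ of triangular automorphisms of $\AA^{2l}_C$ is
congruent to the identity modulo~$f$ and satisfies
$W(\xi,0)=(\Phi(\xi),0)$ for every point $\xi$, with values in any
$C$-algebra, such that $\Psi(\Phi(\xi))=\xi$.  If $\Phi$ and $\Psi$ are
linear, then so is~$W$.
\end{lemma}
\begin{proof}
Apply in turn the four maps that send $(\xi,\eta)$ to
$$
 (\xi,\eta+\Phi(\xi)),\qquad(\xi-\Psi(\eta),\eta),\qquad
 (\xi+\eta,\eta),\qquad(\xi,\eta-\xi).
$$
The composite has the stated effect on $(\xi,0)$, and it is the identity
when $\Phi$ and $\Psi$ are.
\end{proof}

Fix generators $a,w_1,\dots,w_l$ of $D$, so that $Z\subseteq\AA^{1+l}$.
Add coordinates $w_1',\dots,w_l'$ and $w''$, and put $m=2l+2$.  Let
$Y_c\subseteq\AA^m\times\AA^1$ be the reduced union
$$
 Y_c=\{(a,\ww)\in Z,\ \ww'=0,\ w''=0\}\cup
     \{(a,\ww,s)\in\Sigma_c,\ \ww'=0\}.
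$$
Its ideal $J_c$ is generated by $I(Z)$, the variables $\ww'$, and
$w''I(\Sigma_c)$.  If the polynomials $\wt b$ and $\wt c$ restrict to
$b$ and $c$ on $\Lambda$, then $I(\Sigma_c)$ is generated by
$I(\Lambda)$ and $\wt b-(s-1)(a-1)^2\wt c$, since $a$ vanishes
on~$\Lambda$.

The scheme $Z$ has an $\FF$-point with $a=1$.  Translate the
coordinates other than $a$ so that this point becomes
$\one=(1,\dots,1)\in\AA^m$, and rename the coordinates
$x_1=a,x_2,\dots,x_m$.  Put $S=\FF[x_1,\dots,x_m,s]$.  In summary,
\begin{equation}\label{eq:generators}
 J_c=\langle g_1+h_c,g_2,\dots,g_q\rangle
 \quad\text{with}\quad h_c\in(s-1)(a-1)^2S\ \text{ and }\ h_0=0,
\end{equation}
where $g_1,\dots,g_q$ vanish at $\one$ and depend on neither $s$
nor~$c$.  After scaling, we may take the $g_j$ to have integer
coefficients.  The polynomial $h_c$ for $c=c_\uu$ is computed from
$\uu$ by substituting into $c_\uu$ fixed polynomials that restrict to
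$t_0^{\pm1},\dots,t_8^{\pm1}$ on~$\Lambda$.

\begin{thm}\label{t:family}
Let $c=c_\uu$.
\begin{enumerate}
\item If $\uu\in\Omega$, then $\Theta(J_0)=J_c$ for a tame automorphism
$\Theta$ of $S$ that fixes $a$ and $s$ and is congruent to the identity
modulo $(a-1)^2$.
\item If, over $\KK$, the group $\Gm$ acts on $Y_c^\times$ with $s$
homogeneous of nonzero degree, then $\uu\in\Omega$.
\item The elements $a-1$ and $s-1$ are nonzerodivisors modulo $J_c$.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), Lemma~\ref{l:orbit} and Proposition~\ref{p:translate} provide
an automorphism $\varphi$.  Lift $\varphi(w_i)$ and $\varphi^{-1}(w_i)$
to polynomials in $\FF[a,s][\ww]$ that are congruent to $w_i$ modulo
$(a-1)^2$.  Apply Lemma~\ref{l:whitehead} over $\FF[a,s]$ to the
resulting maps, and extend $W$ by the identity on~$w''$.  Then
$W(Y_c)=Y_0$, so $\Theta=W^*$ works.

For (2), the second set in the definition of $Y_c$ is an irreducible
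component, and the first is the union of the remaining components.
They meet in $\Sigma_c$.  Thus Proposition~\ref{p:rigid} applies, and
$c\in M\otimes\KK$.  As $c$ is defined over $\FF$, it lies in $M$, and
Lemma~\ref{l:orbit} finishes the argument.

For (3), note that $Y_c$ is reduced and has no component in $\{a=1\}$
or $\{s=1\}$.
\end{proof}

\section{Undecidability of torus actions and multigradings}\label{s:gradings}

To pass from $Y_c$ to an irreducible variety, we make it a nonnormal
locus.  Write $\rank A$ for the largest rank of a faithful grading of a
finitely generated domain~$A$ over~$\kk$.  It is at most $\dim A$.

\begin{proof}[Proof of Theorem~\ref{t:grading}]
Put $S'=\kk[x_1,\dots,x_m,s^{\pm1}]$, and consider the domain
$$
 A(c)=S'\oplus J_cS'y\oplus y^2S'[y]\ \subseteq\ S'[y].
$$
It is generated over $S'$ by $y^2$, $y^3$, and the products of $y$ with
the generators \eqref{eq:generators}, so elimination over $\FF$ computes
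a presentation.  Let $A=A(0)$ and $A_\uu=A(c)$ for $c=c_\uu$.  If
$\uu\in\Omega$, then $\Theta$ induces an isomorphism $A\cong A_\uu$.

Suppose that $\uu\notin\Omega$.  The normalization of $A_\uu$ is
$S'[y]$, and the radical of the conductor is $\langle J_c,y\rangle$.
Hence every $\Gm$-action on $A_\uu$ induces one on $Y_c^\times$.  By
Theorem~\ref{t:family}(2), the unit $s$ has degree $0$ in every
$\ZZ$-grading of $A_\uu$, and therefore in every $\ZZ^r$-grading.  Any
such grading descends to $\ol A=A_\uu/(s-1)A_\uu$.  By Krull's
intersection theorem, every nonzero homogeneous element of $A_\uu$ is a
power of $s-1$ times a homogeneous element, of the same degree, that is
nonzero in~$\ol A$.  Thus faithful gradings remain faithful.

By \eqref{eq:generators} and Theorem~\ref{t:family}(3), the ring $\ol A$
is the image of $A_\uu$ in $S'[y]/\langle s-1\rangle$ and equals the
domain $A/(s-1)A$.  Moreover $A=\ol A[s^{\pm1}]$, because the $g_j$ do
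not involve~$s$.  Therefore
$\rank A_\uu\le\rank\ol A<\rank A$.
\end{proof}

\section{Undecidability of binomial and unital ideals}\label{s:binomial}

\subsection{Encoding equations by binomials}\label{sub:encode}

Set $g_j=0$ for $q<j\le2q$.  Since $g_j(\one)=0$, each $g_j$ is an
alternating sum
$$
 g_j=m_{j,1}-m_{j,2}+\dots+m_{j,2\ell-1}-m_{j,2\ell}
$$
of monomials in $x_1,\dots,x_m$, each with coefficient~$1$.  (In
characteristic $p$, first lift the coefficients to integers with
sum~$0$.)  By padding with $1-1$, we make $\ell\ge4$ independent of $j$,
and divisible by the characteristic if that is positive.  For $j=2q$
we choose $m_{2q,3}=m_{2q,6}=a$ and all other monomials equal to~$1$.

Introduce variables $y_0$ and $y_{j,i}$ for $1\le j\le2q$ and
$i\in\ZZ/2\ell$.  Their number $r=1+4q\ell$ is nonzero in~$\FF$.  Define
linear forms
$$
 d_{j,i}=y_{j,i}-y_{j,i+1}\quad\text{and}\quad
 \ol y_j=\sum_{i\text{ odd}}d_{j,i}=-\sum_{i\text{ even}}d_{j,i}.
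$$
The forms
\begin{equation}\label{eq:basis}
 y_0,\qquad y_{j,1},\qquad \ol y_j,\qquad d_{j,i}\ \ (3\le i\le2\ell)
\end{equation}
are a system of linear coordinates on $\AA^r$.  Indeed, $y_{j,1}$ and
$d_{j,3},\dots,d_{j,2\ell}$ have the same span as the $y_{j,i}$ with
$i\ne2$, while $y_{j,2}$ occurs in $\ol y_j$.

Let $\mu_c\in S^r$ be the vector with entries $y_0=1$ and
$y_{j,i}=m_{j,i}$, except that its entry $y_{1,2}$ is $m_{1,2}-h_c$.  Its
coordinates $\ol y_1,\dots,\ol y_q$ are the generators
\eqref{eq:generators} of $J_c$, and its remaining coordinates $\ol y_j$
vanish.  Its coordinates $d_{2q,3}$ and $d_{2q,6}$ both equal $a-1$.

In the affine space $V$ with coordinates $x_1,\dots,x_m,s,\yy$, consider
\begin{align*}
 X_1&=\{d_{j,i}=0\text{ for all $j$ and all odd }i\},&
 X_3=L_c&=\{\yy=y_0\mu_c\},\\
 X_2&=\{d_{j,i}=0\text{ for all $j$ and all even }i\},&
 X_4=H&=\Big\{\xx=\one,\ y_0\prod y_{j,i}=1\Big\}.
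\end{align*}
These are smooth, geometrically irreducible varieties, and the displayed
equations generate their ideals.  The variety $H^\times$ is isomorphic
to a torus.  In the coordinates \eqref{eq:basis}, $X_1$ is cut out by
the $\ol y_j$ and the $d_{j,i}$ with $i$ odd, and $X_2$ is cut out by
the $\ol y_j$ and the $d_{j,i}$ with $i$ even.

\begin{defn}\label{d:ideal}
In the polynomial ring with variables
$x_1,\dots,x_m,s,s',\yy,e_1,\dots,e_4$, set
$$
 I(c)=\langle ss'-1\rangle+\langle e_ie_j\mid i<j\rangle+
 \sum_{i=1}^4\langle e_iI(X_i)\rangle
 \quad\text{and}\quad
 I'(c)=I(c)+\langle e_1^2,\dots,e_4^2\rangle.
$$
\end{defn}

For $c=0$ all the generators are unital binomials.  Only one generator
depends on~$c$, namely $e_3\big(y_{1,2}-(m_{1,2}-h_c)y_0\big)$.  The
quotient by $I(c)$ is
$$
 \kk[V^\times]\oplus\bigoplus_{i=1}^4e_i\,\kk[X_i^\times][e_i].
$$
It is reduced, with components $V^\times$ and $X_i^\times\times\AA^1$,
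and $V^\times$ meets $X_i^\times\times\AA^1$ in the reduced scheme
$X_i^\times$.  The radical of $I'(c)$ is the prime ideal of~$V^\times$.
The annihilator of $e_i$ modulo $I'(c)$ is the prime ideal
of~$X_i^\times$.

\subsection{Constructing unital models}

\begin{prop}\label{p:positive}
If $\uu\in\Omega$ and $c=c_\uu$, then a tame automorphism defined over
$\FF$ takes $I(0)$ to $I(c)$ and takes $I'(0)$ to $I'(c)$.
\end{prop}
\begin{proof}
It suffices to find a tame automorphism of $S[\yy]$ that fixes $s$,
stabilizes the ideals of $X_1$, $X_2$, and $H$, and takes the ideal of
$L_0$ to that of~$L_c$.  The ideal of $H$ contains $a-1$, so it is
stable under every automorphism that fixes $a$ and is congruent to the
identity modulo $a-1$.

Extend $\Theta$ from Theorem~\ref{t:family}(1) by the identity on~$\yy$.
It stabilizes the ideals of $X_1$, $X_2$, and $H$.  It takes the ideal
of $L_0$ to that of $\{\yy=y_0\mu'\}$, where $\mu'=\Theta(\mu_0)$.  It
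remains to transform $\mu'$ into $\mu_c$ by a tame $S$-linear
automorphism of $S^r$ that fixes $y_0$, stabilizes $X_1$ and $X_2$, and
is congruent to the identity modulo $a-1$.  We correct the coordinates
\eqref{eq:basis} in three steps, using that $\mu'\equiv\mu_c$ modulo
$(a-1)^2$.

First correct each $y_{j,1}$ by adding a multiple of $y_0$.  The
coefficient is divisible by $(a-1)^2$.

Next, the coordinates $d_{2q,3}$ and $d_{2q,6}$ equal $a-1$ on both
vectors.  Correct every other $d_{j,i}$ in \eqref{eq:basis} by adding a
multiple of $d_{2q,3}$ if $i$ is odd, and of $d_{2q,6}$ if $i$ is even.
The coefficients are divisible by $a-1$.

Finally, the coordinates $\ol y_j$ of $\mu'$ and $\mu_c$ form vectors
$(\xi',0)$ and $(\xi,0)$ in $S^q\times S^q$.  The entries of $\xi'$
generate $\Theta(J_0)=J_c$, and so do those of~$\xi$.  The entries of
$\xi-\xi'$ lie in $J_c\cap(a-1)S$, which is $(a-1)J_c$ by
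Theorem~\ref{t:family}(3).  Hence $\xi=\Phi\xi'$ and $\xi'=\Psi\xi$ for
matrices $\Phi$ and $\Psi$ congruent to the identity modulo $a-1$.
Lemma~\ref{l:whitehead} supplies the required change of the
coordinates~$\ol y_j$.

Each step stabilizes $X_1$ and $X_2$, by their description in the
coordinates \eqref{eq:basis}.
\end{proof}

\subsection{Group actions from binomial models}

This subsection takes place over~$\KK$.  We need two results of Eisenbud
and Sturmfels.  The associated primes of a binomial ideal are binomial
\cite[Theorem~6.1]{ES96}.  A binomial prime becomes unital after the
variables are rescaled \cite[Corollary~2.6]{ES96}.  Thus the coordinate
ring of a variety with binomial ideal is an affine semigroup ring
$\KK[\mathcal Q]$, in which every variable is a scalar multiple,
possibly zero, of a monomial.  The torus $\Hom(\ZZ\mathcal Q,\KK^*)$ of
the variety acts diagonally on the ambient space.

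\begin{lemma}\label{l:transversal}
Let $U$, $X$, and $H'$ be subvarieties of an affine space, all with
binomial ideals, such that $X,H'\subseteq U$.  Assume that $X$ is smooth
and that $H'$ is isomorphic to a torus.  Let $\xi,\xi'\in X\cap H'$ be
points at which the tangent spaces of $X$ and $H'$ span that of~$U$.
Then some element $\tau$ of the torus of $U$ takes $\xi$ to $\xi'$, and
every such $\tau$ stabilizes~$X$.
\end{lemma}
\begin{proof}
The ring $\KK[H']$ is a semigroup ring generated by its units, so its
semigroup is a group.  Each variable is therefore either zero or a unit
on~$H'$.  Let $F$ be the set of variables that are units on~$H'$.

Write $\KK[U]=\KK[\mathcal Q]$, and view $\xi$ and $\xi'$ as semigroup
homomorphisms $\mathcal Q\to\KK$.  They are nonzero on the same face of
$\mathcal Q$.  Their ratio is a character of the group generated by
that face, and it extends to $\ZZ\mathcal Q$ because $\KK^*$ is
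divisible.  This produces~$\tau$.

Let $\pi$ be the linear projection that sets the variables outside $F$
to zero.  It fixes $H'$ pointwise.  Call a nonzero term \emph{inner} if
it involves only variables in~$F$.  A binomial that vanishes at $\xi$
has either two inner terms or none, and $\pi^*$ accordingly fixes it or
kills it.  Hence $\pi(X)\subseteq X$.  Moreover, the scheme
$X'=U\cap\pi^{-1}(X)$, which contains $X$, is cut out in $U$ by those
binomial generators of $I(X)$ that have two inner terms.  Such a
binomial vanishes at both $\xi$ and $\tau\xi$, so $\tau$ scales its two
terms equally.  Thus $\tau$ stabilizes~$X'$.

The map $1-\pi$ kills $T_\xi H'$ and maps $T_\xi X$ into itself, so it
maps $T_\xi U$ into $T_\xi X$.  If $\theta\in T_\xi X'$, then
$\pi\theta\in T_\xi X$, and hence
$\theta=\pi\theta+(1-\pi)\theta\in T_\xi X$.  Since $X$ is smooth, it
follows that $X$ is the only irreducible component of $X'$
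through~$\xi$.  The same holds at~$\xi'$.  As $\tau X$ is a component of
$X'$ through $\xi'$, it equals~$X$.
\end{proof}

\begin{prop}\label{p:negative}
Let $c=c_\uu$.  If the quotient by $I(c)$ or by $I'(c)$ is isomorphic,
over~$\KK$, to the quotient of a polynomial ring by a binomial ideal,
then $\uu\in\Omega$.
\end{prop}
\begin{proof}
The binomial presentation embeds $V^\times$ and the $X_i^\times$ in a
new affine space.  By the remarks after Definition~\ref{d:ideal}, each
of their ideals is an associated prime of the given binomial ideal or a
sum of two associated primes.  All of these ideals are therefore
binomial.  Let $T$ be the torus of $V^\times$ in this embedding.

We compute in the original coordinates.  For $\alpha\in\KK^*$, let
$\xi_\alpha$ be the point with $s=\alpha$ and all other coordinates
equal to~$1$.  It lies on $X_1$, $X_2$, $L_c$, and~$H$.  The tangent
space of $H$ there consists of the vectors whose $\xx$-components
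vanish and whose $\yy$-components sum to zero.  Each of $X_1$, $X_2$,
and $L_c$ is a vector bundle over the $(\xx,s)$-space, and its fiber
through $\xi_\alpha$ contains the vector $(1,\dots,1)$, whose entries
sum to $r\ne0$.  Hence each of them is transversal to $H$
at~$\xi_\alpha$.

By Lemma~\ref{l:transversal}, the subgroup $T'\subseteq T$ that
stabilizes $X_1^\times$, $X_2^\times$, and $L_c^\times$ moves $\xi_1$ to
every~$\xi_\alpha$.  The unit $s$ is an eigenfunction of $T$, so its
character maps $T'$ onto~$\KK^*$.  Consequently $T'$ has a
one-parameter subgroup for which $s$ has nonzero degree.

Let $V_0=\{\yy=0\}$ be the zero section.  We have $L_c\cong
V_0\times\AA^1$, with coordinate $y_0$ on the second factor.  The
intersection $L_c\cap X_1$ contains $V_0$ and lies in the hypersurface
$(a-1)y_0=0$ of~$L_c$.  Thus $V_0^\times$ is an irreducible component of
$L_c^\times\cap X_1^\times$, so the one-parameter subgroup stabilizes
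it.  At a point $\eta\in V_0$,
$$
 T_\eta X_1+T_\eta X_2=T_\eta V_0\oplus\{\ol y_1=\dots=\ol y_{2q}=0\}
 \quad\text{and}\quad
 T_\eta L_c=T_\eta V_0\oplus\KK\mu_c(\eta).
$$
The second space lies in the first exactly when the generators of $J_c$
vanish at~$\eta$.  Hence the one-parameter subgroup stabilizes the
reduced scheme $Y_c^\times\subseteq V_0^\times$, and
Theorem~\ref{t:family}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:binomial}]
Take $I=I(0)$ and $I_\uu=I(c_\uu)$, or $I=I'(0)$ and $I_\uu=I'(c_\uu)$
for the version with prime radicals.  Proposition~\ref{p:positive} gives
$(1)\Rightarrow(2)$.  The implications
$(2)\Rightarrow(3)\Rightarrow(4)\Rightarrow(5)$ are immediate.
Proposition~\ref{p:negative} gives $(5)\Rightarrow(1)$.
\end{proof}

\begin{cor}\label{c:degree}
For $n$ as in Theorem~\ref{t:binomial}, no computable function $\beta$
has the following property: if an ideal of $\kk[x_1,\dots,x_n]$
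generated in degrees at most $d$ is binomial after an automorphism, then
it is binomial after an automorphism $\gamma$ such that $\gamma$ and
$\gamma^{-1}$ have degree at most $\beta(d)$.
\end{cor}
\begin{proof}
Suppose that $\beta$ exists, and let $d$ bound the degrees of the
generators of~$I_\uu$.  The pairs of mutually inverse polynomial maps of
degree at most $\beta(d)$ form an explicit affine scheme over~$\FF$,
which parametrizes the ideals $I_\uu.\gamma$.  The locus of binomial
fibers of such a family is constructible and computable
\cite[Algorithm~4.2]{KMM19}.  By Theorem~\ref{t:binomial} it is nonempty
exactly when $\uu\in\Omega$, so membership in $\Omega$ would be
decidable.
\end{proof}

\section{Detecting projective toric varieties}\label{s:projective}

In this section the field is computable and algebraically closed.  The
algorithm of \cite[Section~5.2]{KMM19} looks for an equivariant
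projective embedding.  A nonnormal variety need not have one: the nodal
cubic is an example, although $\Gm$ acts on it with a dense orbit.  We
instead work on the normalization and test which linear automorphisms
descend.  The test compares Hilbert polynomials of graphs, in the spirit
of Yasuda's computation of Iso schemes \cite{Yas21}.

\begin{alg}\label{a:projective}
Find the largest torus acting on a projective variety.
\begin{description}
\item[Input] a projective variety $X$, with its embedding
\item[Output] the largest dimension of a torus acting faithfully on $X$
\end{description}
\begin{enumerate}
\item Compute the normalization $\nu:\wt X\to X$.  Replace the embedding
of $X$ by a Veronese embedding for which $\mathcal L=\nu^*\OO(1)$ is very
ample, and embed $\wt X$ in $\PP^N$ by the complete linear system.
\item Compute the stabilizer $\wt G\subseteq\GL_{N+1}$ of $\wt X$.
\item For $\gamma\in\wt G$, let $p_\gamma(i,j)$ be the bigraded Hilbert
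polynomial of the image $\Delta_\gamma\subseteq X\times X$ of
$(\nu,\nu\gamma)$.  Compute the locus $G\subseteq\wt G$ where both
$p_\gamma(i,0)$ and $p_\gamma(0,i)$ equal the Hilbert polynomial
$p_X(i)$ of~$X$.
\item Return $\max_\delta\dim(G\cap\delta T_0\delta^{-1})-1$, where
$T_0$ is the diagonal torus and $\delta$ ranges over $\GL_{N+1}$.
\end{enumerate}
\end{alg}

\begin{proof}[Proof of Theorem~\ref{t:projective}]
We first check that the steps are effective.  The integral closure of
the homogeneous coordinate ring of $X$ is computable \cite{dJ98} and
equals $\bigoplus_{i\ge0}H^0(\wt X,\nu^*\OO(i))$.  For step~(1), search
for a Veronese subring of it that is generated in degree~$1$.  Step~(2)
is a containment locus \cite[Algorithm~2.9]{KMM19}.  In step~(3), the
bihomogeneous ideal of $\Delta_\gamma$ arises by elimination from an
ideal whose generators depend polynomially on~$\gamma$.  A comprehensive
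Gr\"obner basis \cite{Wei92,MW10} partitions $\wt G$ into finitely many
constructible sets on which the initial ideal is constant, at closed and
nonclosed points alike.  This determines $p_\gamma$, and hence~$G$.  The
same tool computes the fiber dimensions in step~(4).

Both projections $\Delta_\gamma\to X$ are finite and birational.  If
$\pi$ is the first one, then $p_\gamma(i,0)-p_X(i)$ is the Hilbert
polynomial of the cokernel of $\OO_X\to\pi_*\OO_{\Delta_\gamma}$.  It
vanishes exactly when $\pi$ is an isomorphism, and likewise for the
second projection.  Thus $\gamma\in G$ if and only if $\gamma$ descends
to an automorphism of $X$ over the residue field of~$\gamma$.  In
particular $G$ is a constructible subgroup, hence a closed one.  Every
torus in $\GL_{N+1}$ is conjugate to a subtorus of $T_0$, so the output
is one less than the dimension of a maximal torus of~$G$.

Suppose that a torus $T$ acts faithfully on $X$.  The action lifts to
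$\wt X$.  Every line bundle on a normal variety with a torus action
admits a linearization \cite[Section~5.2]{Bri18}, so $T$ acts on
$H^0(\wt X,\mathcal L)$.  Its image and the scalars generate a torus of
dimension $\dim T+1$ in~$G$.

Conversely, let $T\subseteq G$ be a maximal torus; it contains the
scalars.  The generic point of $T$ lies in $G$.  Hence the action on
$\wt X$ descends to a morphism $U\times X\to X$ for some dense open
$U\subseteq T$.  The closed points of $T$ act by automorphisms of $X$,
so translating $U$ extends this morphism to an action of $T$ on~$X$.
Only the scalars act trivially, so a torus of dimension $\dim T-1$ acts
faithfully.

Finally, the general orbits of a faithful torus action on a variety have
the dimension of the torus.  Thus $X$ has a torus action with a dense
orbit if and only if the output is $\dim X$.
\end{proof}

\section{Conclusion}

The hypothesis in \cite{KMM19} that the automorphisms come from a given
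family of finite type cannot be removed from the tests for binomial and
unital ideals.  Theorem~\ref{t:binomial} shows this for reduced schemes
with five components, and also for irreducible schemes with embedded
components.

The statement one would most like is the same theorem for schemes that
are both reduced and irreducible, and we have not proved it.  Our
argument reads $Y_c$ off the way the components meet, even when
$\uu\in\Omega$.  On a toric variety, every locus defined in such an
intrinsic way is a union of torus orbits, which leaves no room
for~$Y_c$.  Theorem~\ref{t:grading} does show that the codimension of a
general orbit of a largest torus is not computable for affine varieties.
It does not show that one cannot test whether this codimension is zero.
The first problem below therefore remains open; it is Problem~3
of~\cite{KMM19}.

\begin{prob}
Is it decidable whether an irreducible affine variety is toric?
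\end{prob}

\begin{prob}
Is it decidable whether an ideal is monomial after an automorphism?
\end{prob}

\begin{prob}
Does Theorem~\ref{t:grading} hold with smooth varieties?
\end{prob}

\end{document}
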